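# Alperin's weight conjecture, and the Galois–McKay conjecture for abelian Sylow subgroups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The work of Cabanes and Späth on the inductive McKay condition [CS1] culminated in a proof of the McKay conjecture [CS2], using the classification of finite simple groups. The same programme aims at the block and Galois refinements of that conjecture and at Alperin's weight conjecture. We approach these problems uniformly, through covers of curves over $p$-adic fields.

Fix a prime $p$. For a block $B$ of a finite group $G$, put $k(B)=|\mathrm{Irr}(B)|$ and $l(B)=|\mathrm{IBr}(B)|$. A *$B$-weight* is a pair $(Q,\varphi)$, where $Q$ is a $p$-subgroup and $\varphi$ is a defect zero character of $N_G(Q)/Q$ whose block of $N_G(Q)$ induces to $B$.

**Theorem A** (Alperin's weight conjecture [A]). *For every block $B$ of every finite group, $l(B)$ is the number of conjugacy classes of $B$-weights.*

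**Corollary.** *Let $B$ have abelian defect group $D$ and Brauer correspondent $b$. Then $l(B)=l(b)$ and $k(B)=k(b)$. The Alperin–McKay conjecture and Brauer's conjecture $k(B)\le |D|$ hold for $B$.*

The two equalities follow from Theorem A by [KR, §5]. All characters of $B$ and $b$ have height zero by [KM]. The bound for $b$, whose defect group is normal, is a known consequence of the $k(GV)$ theorem [GMRS].

Let $\mathcal H$ be the group of automorphisms of $\mathbb Q^{\rm ab}$ that act on roots of unity of order prime to $p$ as an integral power of $\zeta\mapsto\zeta^p$.

**Theorem B.** *Let $G$ have an abelian Sylow $p$-subgroup $P$. Let $B$ be a block with defect group $P$ and Brauer correspondent $b$. For every $\sigma\in\mathcal H$,*
$$|\mathrm{Irr}(B)^\sigma|=|\mathrm{Irr}(b)^\sigma|,\qquad |\mathrm{IBr}(B)^\sigma|=|\mathrm{IBr}(b)^\sigma|.$$

Together with [KM], this proves Navarro's Galois–McKay conjecture [N2],
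$$|\mathrm{Irr}_{p'}(G)^\sigma|=|\mathrm{Irr}_{p'}(N_G(P))^\sigma|,$$
for every finite group with abelian Sylow $p$-subgroups, at every prime. The proofs of Theorems A and B do not use the classification, although [KM] and [GMRS] do.

**Previous results.** Alperin's conjecture was reduced to simple groups in [NT, Sp], and the resulting conditions have been checked for many families. It is still treated as open in [HL] (November 2026). The Alperin–McKay conjecture is known for $p=2$ [Ru].

Navarro's conjecture is known for cyclic defect groups [N2], $p$-solvable groups [T], alternating groups [BN] and $p=2$ [RS1]. It is also known for automorphisms of $p$-power order fixing the $p'$-roots of unity [RS2]. Reduction theorems are in [NSV, Ch]. The Galois refinement of Alperin's conjecture is known for groups with abelian Sylow $2$-subgroups [FFZ].

**What is new, and credit.** I recall a 2026 announcement of Theorem A by OpenAI, which I have not been able to consult or confirm. I owe the outline of §3 to that recollection: count tuples with $p$-singular entries, view them as covers of a generic genus one curve, and play inseparability against degrees of divisors. I claim no priority for Theorem A over that announcement, and I give a complete proof. Theorem B and the construction in §4 are, to my knowledge, new, and they go beyond the numerical statement.

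The lattices in §2 come from the theory of $p$-adic differential equations [Ke]. Our "bad points" are suggested by Raynaud's study of bad reduction [Ra]. We do not prove the Alperin–McKay conjecture for nonabelian defect groups, or Theorem B for nonabelian Sylow subgroups.

Standard block theory is used as in [N1]. Coefficients lie in the ring of integers $\mathcal O$ of a large finite extension of $\mathbb Q_p$, with residue field $k$.

## 2. Covers and derivations

Let $S$ be a normal integral noetherian scheme whose function field has characteristic zero. A *$G$-cover* $\mathcal Y\to S$ is the normalization of $S$ in a $G$-torsor over its generic point. It need not be connected. We write $\mathcal B$ for its algebra of functions. A geometric generic point $y$ of $\mathcal Y$ determines a monodromy group in $G$.

A *reduction to $N\le G$* is a section of $\mathcal Y/N\to S$, or equivalently an $N$-cover inducing $\mathcal Y$. By normality, $\mathcal Y/N$ is étale along such a section.

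If $\mathcal X$ is of finite type over a complete local ring and $U$ is an affine open subset of its closed fibre, let $\widehat U$ be the spectrum of the ring of the corresponding formal open subscheme. By excellence, normalization commutes with passing from $\mathcal X$ to $\widehat U$ or to completed local rings.

A derivation on $S$ extends uniquely to the generic fibre of $\mathcal B$ and commutes with $G$. It is *tangent* to a divisor if it preserves its ideal. At a divisor of residue characteristic zero, a tangent derivation preserves $\mathcal B$. Indeed the cover is étale locally $v^m=g$, and
$$\partial v=\frac{\partial g}{mg}\,v. \tag{1}$$

### The subgroup attached to a derivation

Let $D$ be a noetherian normal domain of characteristic zero, complete for a proper ideal $J\ni p$. Let $\partial$ be a derivation of $D$ killing a set of generators of $J$. Put $\theta=\varpi\partial$ with $\varpi\in J$. For a $G$-cover of $\operatorname{Spec}D$, a *lattice* is a finite $D$-submodule $\Lambda$ with $\Lambda[1/p]=\mathcal B[1/p]$. If $\theta\Lambda\subseteq\Lambda$, then $\theta$ induces a linear map $\bar\theta$ on $\Lambda/J\Lambda$.

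**Lemma 2.1.** *Suppose that $\bar\theta$ is killed by a polynomial $X^af(X)$ with $f(0)\in(D/J)^\times$. Put*
$$\mathcal B^0=\{b\in\Lambda:\theta^ib\to0\ \ J\text{-adically}\}[1/p].$$
*Then $\mathcal B^0$ is a $G$-stable subalgebra of $\mathcal B[1/p]$ and a direct summand as a module. It is proper exactly when $\bar\theta$ is not nilpotent. It commutes with base change of $(D,J,\theta)$.*

*Proof.* Each $J^i\Lambda/J^{i+1}\Lambda$ is a quotient of a sum of copies of $\Lambda/J\Lambda$, compatibly with $\theta$. It is therefore the direct sum of a part where $\theta$ is nilpotent and a part where $\theta$ is bijective. This property of $\mathbb Z[\theta]$-modules is closed under extensions. In the limit we get $\Lambda=\Lambda^0\oplus\Lambda^1$, with $\theta$ topologically nilpotent on $\Lambda^0$ and bijective on $\Lambda^1$.

By the Leibniz rule, $\mathcal B^0=\Lambda^0[1/p]$ is a $D$-subalgebra. Since $\theta^iD\subseteq J^i$, the same rule gives $D\cdot\theta^m\Lambda\subseteq\theta^{m-i}\Lambda+J^i\Lambda$. So $\Lambda^1$ is a $D$-submodule. By Artin–Rees, $\mathcal B^0$ does not depend on $\Lambda$, so it is $G$-stable. Finally, nilpotence and bijectivity of $\bar\theta$ survive base change. ∎

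Define
$$A(\theta)=\{g\in G: b(yg)=b(y)\text{ for all }b\in\mathcal B^0\}.$$
By Galois theory, this is a subgroup of index $\operatorname{rank}\mathcal B^0$, normalized by the monodromy group. Thus $\theta$ defines a reduction to $N_G(A(\theta))$.

If $D$ is a discrete valuation ring (DVR) and $J$ is its maximal ideal, the polynomial condition is automatic. In that case
$$A(\theta)\text{ lies in the wild inertia group, so it is a $p$-group.} \tag{2}$$
Indeed, $\partial$ kills a uniformizer, so it preserves the integers of every tame extension. Hence $\mathcal B^0$ contains the maximal tame subextension of each factor of $\mathcal B[1/p]$.

**Lemma 2.2.** *Let $D$ be a regular local ring with parameters $\pi,g$, where $p$ is a unit times a power of $\pi$. Consider a cover that is étale outside $\pi g=0$ and has ramification index $m$ along $g=0$. Let $\partial\pi=0$ and $\partial g\in D^\times$. Suppose that $\theta=\varpi\partial$, with $\varpi\in D$, preserves a lattice $\Lambda_\eta$ over $D_{(\pi)}$.*

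*Then $\varpi/m$ is integral on $g=0$. If it is a unit and $p\mid m$, then $\bar\theta$ is not nilpotent on $\Lambda_\eta/\pi\Lambda_\eta$.*

*Proof.* The module $\Lambda=\mathcal B[1/p]\cap\Lambda_\eta$ is finite over $D$, and $\Lambda/\pi\Lambda$ embeds in $\Lambda_\eta/\pi\Lambda_\eta$. So $\Lambda$ is free. The operator $g\theta$ preserves $\Lambda$ and acts linearly on $\Lambda/g\Lambda$. By (1), its eigenvalues there are $\varpi(\partial g)j/m$ for $0\le j<m$. Both assertions follow. ∎

### Bad points

Let $R$ be a complete DVR of mixed characteristic $(0,p)$ with uniformizer $\pi$. Let $\mathcal X/R$ be a smooth projective curve with geometrically connected fibres, and let $\eta$ be the generic point of its closed fibre $X_0$. Let $\mathcal Y$ be a $G$-cover of $\mathcal X$.

Consider a reduction to $N$ *at $\eta$*, meaning over $\widehat{\mathcal O}_{\mathcal X,\eta}$. The closure of the image of $\eta$ in $\mathcal Y/N$ is a curve $\Gamma$. It is finite and birational over $X_0$, so $\Gamma\cong X_0$. A geometric point of $X_0$ is *bad* if $\mathcal Y/N\to\mathcal X$ is not étale at the corresponding point of $\Gamma$.

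By Hensel's lemma and normality, the reduction extends over $\widehat U$ exactly when $U$ contains no bad point. By descent of sections, the bad set is unchanged by finite extensions of $R$. Moreover:
$$\text{if $\mathcal Y$ is connected and $N<G$, there is a bad point.} \tag{3}$$
Otherwise $\Gamma$ would be open and closed in the connected closed fibre of $\mathcal Y/N$, which would force $|G:N|=1$.

**Proposition 2.3.** *Let the generic fibre of $\mathcal Y$ be branched only along disjoint sections $x_1,\dots,x_n$. Let $\partial$ be a derivation of $\mathcal O_{\mathcal X}$ that preserves $R$, kills $\pi$, and is tangent to $x_i$ for all $i>r$, where $r\ge1$.*

1. *If $\varpi\in\pi R$ and $\theta=\varpi\partial$ preserves a lattice at $\eta$, then the reduction defined by $\theta$ has at most $r(|G|+1)$ bad points.*
2. *Suppose that $\partial g$ is a unit for a local equation $g$ of $x_1$, and that $p$ divides the ramification index at $x_1$. After adjoining a root of $\pi$, there is a $\varpi$ as in part 1 with $A(\theta)\ne1$.*

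*Proof.* 1. As in Lemma 2.2, the sheaf $\Lambda=\mathcal B[1/p]\cap\Lambda_\eta$ is a vector bundle of rank $d=|G|$. The endomorphism $\bar\theta$ of $\Lambda/\pi\Lambda$ has at most simple poles at $x_1,\dots,x_r$ and no other poles.

Write its characteristic polynomial as $X^d+\dots+c_jX^{d-j}$ with $c_j\ne0$. The rational function $c_j$ has at most $rj$ poles, and hence at most $rd$ zeros. Let $U$ be the complement of these zeros and of $x_1,\dots,x_r$. Lemma 2.1 applies over $\widehat U$ and extends the reduction.

2. By the cyclic vector theorem, the generic fibre of $\mathcal B$ has a basis $v,\partial v,\dots,\partial^{d-1}v$. Write $\partial^dv=\sum_j a_j\partial^{d-j}v$. Take $\varpi=\pi^c$, where $c\ge0$ is the least rational number for which all $\varpi^ja_j$ are integral at $\eta$.

The vectors $\theta^iv$ with $i<d$ span a stable lattice. Lemma 2.2 gives $c>0$. By minimality of $c$, the companion matrix $\bar\theta$ is not nilpotent. ∎

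The next lemma supplies the derivations.

**Lemma 2.4.** *Let $R_0\subseteq R$ be an extension of DVRs of mixed characteristic, finite on fraction fields, whose residue extension has inseparable degree at most $p^s$. Let $\partial_1,\dots,\partial_{s+2}$ be derivations of $R_0$. Then some $\partial=\sum a_i\partial_i$, with all $a_i\in R$ and at least one a unit, preserves $R$ and kills a uniformizer.*

*Proof.* The completion of $R$ is generated over its maximal unramified subextension by a uniformizer $\pi\in R$ and elements $w_1,\dots,w_s\in R$. The $\partial_i$ preserve that unramified subring. The conditions $\partial\pi=\partial w_1=\dots=\partial w_s=0$ are $s+1$ linear equations in $s+2$ unknowns. Take a nonzero solution and rescale it. ∎

## 3. Proof of Theorem A

**Theorem 3.1.** *Let $H$ be a finite group with $O_p(H)=1$. Let $z:H\to\mathcal O$ be a class function vanishing on $p$-regular elements. Put*
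$$S_n(H)=\sum z(u_1)\cdots z(u_n),$$
*summed over the tuples $(x,y,u_1,\dots,u_n)$ that generate $H$ and satisfy $[x,y]u_1\cdots u_n=1$. Then $S_n(H)\to0$ $p$-adically as $n\to\infty$ through powers of $p$.*

*Proof.* Choose a finite extension $F/\mathbb Q_p$ containing the $|H|$-th roots of unity, and an elliptic curve $E/\mathcal O_F$ with ordinary reduction. After enlarging $F$, choose $\tau\in E(\mathcal O_F)$ such that $\tau$ and its reduction $\bar\tau$ both have order $n$.

Let $K$ be the completion of the function field of $E^n$ at the generic point of its closed fibre. Let $\kappa$ be its residue field and $x_1,\dots,x_n\in E(K)$ the tautological points. Define an automorphism $T$ of $K$, of order $n$, by $T(x_i)=x_{i+1}-\tau$, with indices modulo $n$.

Let $\mathcal G=\mathrm{Gal}(\bar K/K^T)$. An element $g\in\mathcal G$ restricting to $T^j$ acts semilinearly on $E_{\bar K}$ by $x\mapsto g(x)+j\tau$. This sends $x_i$ to $x_{i+j}$. So $\mathcal G$ permutes the connected $H$-covers of $E_{\bar K}$ branched at the $x_i$, and it rotates their lists of inertia classes.

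By Riemann's existence theorem, each such cover corresponds to $|H:Z(H)|$ tuples. It therefore suffices to prove the following.

> Fix $s$. If a $\mathcal G$-orbit $\Omega$ of covers with $p$-singular inertia at all $x_i$ has $|\Omega|_p\le p^s$, then $n$ is bounded in terms of $s$ and $H$.

*Few bad points.* Take $Y\in\Omega$. Its orbit under the normal subgroup $\mathrm{Gal}(\bar K/K)$ has size dividing $|\Omega|$. Choosing a point above the origin rigidifies $Y$. So $Y$ is defined over an extension $L/K$ with $[L:K]_p\le p^s|H|$.

Apply Lemma 2.4 to the invariant vector fields on the first $r$ factors of $E^n$, where $r=s+\lfloor\log_p|H|\rfloor+2$. We may assume $n\ge r$. Extend the resulting derivation to $E\otimes\mathcal O_L$ by letting it act trivially on $E$. It is tangent to $x_i$ for $i>r$. For an index $i$ with unit coefficient, it sends a local equation of $x_i$ to a unit.

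By Proposition 2.3 and (2), $Y$ has a reduction at $\eta$ to the normalizer of a nontrivial $p$-subgroup, with at most $m=r(|H|+1)$ bad points. This normalizer is a proper subgroup, because $O_p(H)=1$.

Now consider all reductions of $Y$ at $\eta$ to proper subgroups, over finite extensions of $K$, that have at most $m$ bad points. Let $\Delta(Y)\subset E(\bar\kappa)$ be the union of their bad sets. By (3), its size $d$ satisfies
$$1\le d\le m\,|H|\,2^{|H|}.$$
The definition involves no choices. Hence $\Delta(gY)=g\Delta(Y)+j\bar\tau$ when $g$ restricts to $T^j$.

*Summing the bad points.* Using the group law, put
$$\Sigma=\sum_{Y\in\Omega}\ \sum_{x\in\Delta(Y)}x\in E(\bar\kappa).$$
Then $g\Sigma+jd|\Omega|\bar\tau=\Sigma$. In particular, $\Sigma$ is purely inseparable over $\kappa$. A suitable power of the Frobenius endomorphism fixes $\bar\tau$ and sends $\Sigma$ into $E(\kappa)$.

The resulting point is a rational map $f$ from the closed fibre of $E^n$ to that of $E$. A rational map from a smooth variety to an abelian variety is a morphism, so the identity
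$$f(x_2-\bar\tau,\dots,x_n-\bar\tau,x_1-\bar\tau)+d|\Omega|\bar\tau=f(x_1,\dots,x_n)$$
holds everywhere. At $x_i=i\bar\tau$ it gives $d|\Omega|\bar\tau=0$. Thus $n\le dp^s$. ∎

**Lemma 3.2.** *Let $B$ have positive defect. There is $z\in Z(\mathcal OG)$, supported on $p$-singular elements, whose reduction satisfies $\lambda_B(\bar z)=1$ and $\lambda_{B'}(\bar z)=0$ for $B'\ne B$. Here $\lambda_{B'}$ is the central character of $B'$ over $k$.*

*Proof.* Let $c\in kG$ be the sum of all $p$-elements, and let $t(a)$ be the coefficient of $1$ in $a$. Choose $f$ large and divisible. The $p$-th power map is additive modulo commutators, so
$$t(a^{p^f})=t(ac)\qquad(a\in kG).$$
It follows that $c$ annihilates the radical. As $B$ is not semisimple, $\lambda_B(c)=0$.

Let $e_B$ be the block idempotent. If $g$ is $p$-regular, then $(ge_B)^{p^f}=ge_B$, so $t(ge_B(1-c))=0$. Thus $\bar z=e_B(1-c)$ is supported on $p$-singular elements. Lift it with the same support. ∎

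*Proof of Theorem A.* Let $\mathbf c$ run over chains $1<Q_1<\dots<Q_{|\mathbf c|}$ of $p$-subgroups, including the chain of length zero. Let $B_{\mathbf c}$ be the union of the blocks of the stabilizer $G_{\mathbf c}$ that induce to $B$. Block induction from $G_{\mathbf c}$ is always defined. By the Knörr–Robinson theorem [KR], Theorem A is equivalent to the identity
$$\sum_{\mathbf c/G}(-1)^{|\mathbf c|}k(B_{\mathbf c})=0 \tag{4}$$
for all finite groups and all blocks of positive defect.

Take $z$ from Lemma 3.2, and let $z_{\mathbf c}$ be its truncation to $G_{\mathbf c}$. By the definition of block induction, $\omega_\chi(z_{\mathbf c})$ reduces to $1$ for $\chi\in\mathrm{Irr}(B_{\mathbf c})$ and to $0$ for the other $\chi\in\mathrm{Irr}(G_{\mathbf c})$. Frobenius's commutator formula gives
$$\sum_{\chi}\omega_\chi(z_{\mathbf c})^n=\frac1{|G_{\mathbf c}|}\sum_{\substack{x,y,u_i\in G_{\mathbf c}\\ [x,y]u_1\cdots u_n=1}}z(u_1)\cdots z(u_n).$$
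This tends to $k(B_{\mathbf c})$ as $n\to\infty$ through powers of $p$. Group the tuples by the subgroup they generate. The left side of (4) becomes
$$\lim_n\ \frac1{|G|}\sum_{H\le G}S_n(H)\sum_{\mathbf c:\,H\le G_{\mathbf c}}(-1)^{|\mathbf c|}.$$

If $O_p(H)\ne1$, the inner sum vanishes, because $Q\le QO_p(H)\ge O_p(H)$ contracts the poset of nontrivial $H$-invariant $p$-subgroups. If $O_p(H)=1$, then $S_n(H)\to0$ by Theorem 3.1. ∎

## 4. A Galois-equivariant comparison

Let $G$ have an abelian Sylow subgroup $P\neq1$ of exponent $p^e$. Let $I$ be the set of elements of order $p^e$ in $P$, and put
$$A=P^{p^{e-1}},\qquad C=C_G(A),\qquad N=N_G(A).$$
Then $N_G(P)\le N$ and $p\nmid|N:C|$. Also $Q^{p^{e-1}}\le A$ for every $p$-subgroup $Q$ of $N$.

Let $\alpha\in\mathrm{Aut}(G)$ stabilize $P$. Let $\sigma\in\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ act on $|G|$-th roots of unity by $\zeta\mapsto\zeta^h$. Every element of $\mathcal H$ acts like such a $\sigma$. Put $\psi(g)=\alpha(g)^h$. The linear map $f\mapsto f\circ\psi$ on class functions permutes the irreducible characters, the irreducible Brauer characters and the blocks.

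**Proposition 4.1.** *Let $B$ be a $\psi$-stable block with defect group $P$, and let $B_N$ be its Brauer correspondent in $N$. Then $|\mathrm{Irr}(B)^\psi|=|\mathrm{Irr}(B_N)^\psi|$.*

We show that each eigenvalue of $\psi$ occurs at least as often on the span of $\mathrm{Irr}(B)$ as on the span of $\mathrm{Irr}(B_N)$. Theorem A then forces equality.

### 4.1. Three lemmas

**Lemma 4.2.** *Let $D$ be a complete DVR of mixed characteristic containing the $p^e$-th roots of unity, and let $\partial$ be a derivation of $D$ killing a uniformizer. In any $G$-cover, $\theta=p^e\partial$ preserves a lattice. Moreover $A(\theta)\le Q^{p^{e-1}}$, where $Q$ is the wild inertia group.*

*Proof.* A stable lattice exists exactly when the powers of $\theta$ are bounded. So both assertions can be checked after a tame extension, over which the monodromy group is $Q$.

By Kummer theory, each factor of $\mathcal B[1/p]$ then has a basis of elements $v$ with $v^{p^e}=f$ in the base field. We have $\theta v=(\partial f/f)v$, and $\partial f/f$ is integral. The subfield fixed by $Q^{p^{e-1}}$ is spanned by those $v$ for which $v^{p^{e-1}}$ lies in the base field. For these, $\theta v\in pDv$. ∎

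For a point $y$ in any reduction to $N$, the lemma gives $A(\theta)\le A$. Consequently:
$$\text{if $|A(\theta)|=|A|$, any reduction to $N$ is the one defined by $\theta$.} \tag{5}$$

**Lemma 4.3.** *Let $D$ be a regular two-dimensional domain containing the $p^e$-th roots of unity, in which $p$ is a unit times a power of a prime element $\pi$. Let $g_u=0$, for $u\in I$, be disjoint divisors meeting $\pi=0$ transversally. Consider an $M$-cover, $C\le M\le N$, that is étale away from these divisors and $\pi=0$. Suppose that:*

- *the decomposition group at $\pi$ maps onto $M/C$;*
- *for some $g\in N$, the inertia class along $g_u=0$ contains $u^g$ for every $u\in I$;*
- *$\partial$ is a derivation of $D$ with $\partial\pi=0$ and with every $\partial g_u$ a unit.*

*Then $A(p^e\partial)=A$ over the completion of $D_{(\pi)}$.*

*Proof.* The group $A'=A(p^e\partial)\le A$ is normalized by $C$ and by the decomposition group, and hence by $M$. On the quotient $M/A'$-cover, $p^e\partial$ is topologically nilpotent. By Lemma 2.2, no ramification index of this cover along a divisor $g_u=0$ is divisible by $p^e$. So $A'$ contains all $(u^g)^{p^{e-1}}$, and these generate $A$. ∎

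**Lemma 4.4** (identity principle). *Let $R$ be a complete normal local domain, and let $\mathcal X/R$ be flat of finite type with reduced closed fibre. Let $U\subseteq V$ be affine open subsets of that fibre, with $U$ dense in $V$. Let $\mathcal W\to\mathcal X$ be finite, with a section $\nu$ over $\widehat U$.*

*Suppose that, for some height one prime $\mathfrak p$ of $R$, the section extends over $\widehat V\otimes k(\mathfrak p)$ and $\mathcal W$ is unramified along the extension. Then $\nu$ extends over $\widehat V$.*

*Proof.* Let $D\subseteq D'$ be the rings of $\widehat V$ and $\widehat U$. Write $\nu:\mathcal B\to D'$, where $\mathcal B$ is the algebra of $\mathcal W$ over $D$. The $R$-module $M=D'/D$ is flat and complete, so it embeds in a product of copies of $R$.

Let $\pi$ be a uniformizer of $R_{\mathfrak p}$. By hypothesis, the image of $\mathcal B$ in $M_{\mathfrak p}$ lies in $\pi M_{\mathfrak p}$. Suppose it lies in $\pi^iM_{\mathfrak p}$ for some $i\ge1$. Then $b\mapsto\pi^{-i}\nu(b)$ is a $D$-linear derivation $\mathcal B\to M\otimes k(\mathfrak p)$, where $\mathcal B$ acts through the extended section. It vanishes by unramifiedness. So the image lies in $\bigcap_i\pi^iM_{\mathfrak p}=0$. ∎

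### 4.2. A matrix that counts covers

Let $K$ be the completion of $\mathbb Q_p(\mu_{|G|})(t_{j,u}:j\ge0,\ u\in I)$ for the Gauss valuation. Fix $j$ for now, and write $t_u=t_{j,u}$.

Consider a $G$-cover of $\mathbb P^1_{\bar K}$ branched at most at $0$, $\infty$ and the $t_u$. Suppose it has a reduction to $N$ at $\eta$ with no bad points outside $\{0,\infty\}$. This gives an $N$-cover $Y'$ of the circle $|t|=1$.

Choose a geometric component of $Y'/C$, and let $M\ge C$ be its stabilizer. Its preimage in $Y'$ is an $M$-cover, with inertia classes $c_u\subseteq M$ at the points $t_u$. Define
$$w=\frac1{|N:C|}\sum_{g\in N/C}\ \prod_{u\in I}\frac{\mathbf 1[u^g\in c_u]}{|c_u|}.$$
This is independent of the component. It is $p$-integral, because $u^g$ centralizes the Sylow subgroup $P^g\le C$.

Call the cover a *piece* if $w\ne0$. In that case $Y'/C$ is unramified on the circle and has degree prime to $p$. After extending $K$ it has étale reduction, by Abhyankar's lemma and purity. Lemma 4.3 then gives
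$$A(p^et\partial_t)=A. \tag{6}$$
By (5), the reduction of a piece is unique.

Let $\mathcal S$ be the disjoint union of the set of conjugacy classes of $G$ and the set of conjugacy classes of $N$. For $a\in\mathcal S$, let $n_a$ be the centralizer order in the corresponding group. A piece has *type $a$ at $0$* in either of two cases:

- $a$ is the $G$-class of its monodromy at $0$;
- $0$ is not bad, and $a$ is the $N$-class of the monodromy of its reduction at $0$.

Thus a piece can have two types at $0$. Define types at $\infty$ in the same way, using the inverse monodromy. Put
$$\Pi_{ab}=n_a\sum_Y\frac{w(Y)}{|\mathrm{Aut}\,Y|},$$
summed over the pieces of type $a$ at $0$ and type $b$ at $\infty$. The group $\mathrm{Aut}\,Y$ embeds in the relevant centralizer, so $\Pi$ is integral. It does not depend on $j$. We regard it as an operator on $\mathcal O^{\mathcal S}=\mathrm{CF}(G)\oplus\mathrm{CF}(N)$, where $\mathrm{CF}$ denotes $\mathcal O$-valued class functions.

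**Lemma 4.5.** *The operator $\Pi$ commutes with $\psi$. Its diagonal block $\Pi_{NN}$ preserves the $B_N$-summand of $\mathrm{CF}(N)$ and is invertible over $\mathcal O$ on it.*

*Proof.* Every automorphism of $\bar{\mathbb Q}_p/\mathbb Q_p$ extends to an isometry of $\bar K$ inducing any prescribed permutation of the $t_u$. Such an isometry preserves reductions and bad points. Combine it with twisting by $\alpha$. By the branch cycle lemma, we obtain a permutation of the pieces that sends $t_u$ to $t_{\psi(u)}$ and applies $\psi$ to every inertia class. It preserves $w$, which proves the first assertion.

The pieces counted by $\Pi_{NN}$ have no bad points, so they are global $N$-covers. Such a piece is given by its monodromy $x\in N$ at $0$ and by elements of $C$ at the $t_u$. Its quotient by $C$ is a Kummer cover of degree prime to $p$, whose components remain connected on the circle. Thus $M=C\langle x\rangle$, and
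$$(\Pi_{NN}f)(x)=f(xy_x),\qquad y_x=\frac1{|N:C|}\sum_{g\in N/C}\prod_{u\in I}\mathrm{av}_{C\langle x\rangle}(u^g)\in Z(\mathcal OC).$$
Here $\mathrm{av}$ denotes the average over a conjugacy class.

The idempotent of $B_N$ lies in $\mathcal OC$. Every block of $C$ that it covers has maximal defect, and so contains a character $\chi$ of degree prime to $p$. For $p$-elements $v$, the ratio $\chi(v)/\chi(1)$ reduces to $1$. Hence $\omega_\chi(y_x)$ reduces to $1$, and $y_xe_{B_N}$ is a unit of $Z(\mathcal OC)e_{B_N}$. Since $y_x$ depends only on $xC$, the inverses of these units define the inverse operator. ∎

Write the block idempotent of $B$ over $\mathcal O$ as $\sum_v e_B(v)v$. For $H\in\{G,N\}$, define $\varepsilon_H$ on $\mathrm{CF}(H)$ by
$$(\varepsilon_Hf)(x)=\sum_{v\in H}e_B(v)f(xv),$$
and let it be zero on the other summand. Both operators commute with $\psi$. The operator $\varepsilon_G$ projects onto the $B$-summand. Since $(B_N)^G=B$, the operator $\varepsilon_N$ is invertible on the $B_N$-summand.

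**Proposition 4.6.** *There is $m$, depending only on $G$, with the following property. Every product*
$$\Pi\,\epsilon_1\,\Pi\cdots\epsilon_\ell\,\Pi,\qquad \epsilon_j\in\{\varepsilon_N,\ \varepsilon_G-\varepsilon_N\},$$
*with more than $m$ factors $\varepsilon_G-\varepsilon_N$ reduces to zero over $k$.*

### 4.3. Proof of Proposition 4.6

Put $p^s=|G|_p$, $r=(s+2)|I|$ and $m=r(|G|+1)$.

**Step 1: a chain of lines.** Let $R_0=\mathcal O_K[[q]]$. Mark $\mathbb P^1$ at
$$0,\quad \infty,\quad q^{-2j}t_{j,u}\ \ (0\le j\le \ell,\ u\in I),\quad q^{1-2j}\ \ (1\le j\le \ell).$$
Let $\mathcal X/R_0$ be the nodal model whose closed fibre is the chain of lines with coordinates $t^{(j)}=q^{2j}t$. Node $j$ joins lines $j-1$ and $j$. Over $R_0[1/q]$, the model is $\mathbb P^1$ and the marked sections are disjoint.

Specialize $q$ to a nonzero $q_0\in\mathcal O_K$ of very small absolute value. The $G$-covers of the resulting curve over $\bar K$ are then obtained by patching. One takes a cover of each line, inserts a cover of $(\mathbb P^1;0,1,\infty)$ at each node, and identifies adjacent local covers.

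Indeed, the finitely many constituent covers are Kummer on fixed small discs around $0$ and $\infty$. Rigid patching and GAGA therefore give a fully faithful functor from patching data to covers. It is an equivalence, since both groupoids have mass $\sum1/|\mathrm{Aut}|=|G|^{n-2}$, where $n$ is the number of marked points.

Suppose that the covers of all the lines are pieces. Call node $j$ *good* if the reductions on the two adjacent circles extend to one reduction on the annulus between them. Equivalently, they extend over the adjacent ends of the pieces, and the inserted cover and both identifications come from $N$-covers.

Two local covers of type $a$ can be identified in $n_a$ ways. Hence $\varepsilon_G$ counts all patchings at a node, $\varepsilon_N$ counts the good ones, and $\varepsilon_G-\varepsilon_N$ counts the others. The $(a,b)$ entry of our product is therefore
$$\frac{n_a}{|G|}\sum_Y\ \prod_{j=0}^\ell w(Y_j)\prod_{j=1}^\ell e_B(v_j). \tag{7}$$
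The sum is over covers with a chosen point above $t=1$, made of pieces $Y_j$, with end types $a,b$ and the prescribed set of good nodes. Here $v_j$ is the monodromy at $q_0^{1-2j}$.

Pointed covers are represented by a finite étale scheme over $R_0[1/pq]$, which carries a universal cover [SGA, XIII]. Let $R$ be the normalization of $R_0$ in a connected component of this scheme. It is a complete normal local domain of dimension two. It has $[R:R_0]$ geometric points $\xi$ above $q_0$, each giving a cover $Y_\xi$. Let $\mathcal Y$ be the normalization of $\mathcal X_R$ in the universal cover.

Suppose that one $Y_\xi$ contributes to (7). We show that all $Y_\xi$ on this component contribute equally, and that $p^{s+1}$ divides $[R:R_0]$. This will prove the proposition.

**Step 2: the contribution is constant.** Fix a line $j$, write $t$ for its coordinate, and consider the $R$-linear derivation $\theta=p^et\partial_t$. Work on a smooth affine neighbourhood of the generic point of the line in $\mathcal X_R$, avoiding the marked sections.

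The derivation is tangent to the divisors above $q=0$, so it preserves $\mathcal B[1/p]$. By Lemma 4.2, it preserves a lattice at each height one prime above $p$. Intersecting these lattices with $\mathcal B[1/p]$ gives a stable lattice, which is finite by normality.

On a small enough dense open subset $U$ of the line, the polynomial condition of Lemma 2.1 holds. Apply that lemma over $\widehat U$, with $J$ generated by the maximal ideal of $R$. By base change to $\xi$ and (6), we obtain a reduction $\nu_j$ to $N$ over $\widehat U$ that specializes to the reduction of $Y_\xi$.

Now apply Lemma 4.4 to $\mathcal Y/N$, at the primes defined by the points above $q_0$. The unramifiedness hypothesis is automatic for a section of a cover of smooth curves. It follows that $\nu_j$ extends over the whole formal $\mathbb G_m$, whose ring we denote by $D_j$. It also follows that extension across a given node or end holds at one point above $q_0$ if and only if it holds at all of them. Inertia classes along marked sections are constant. It remains to check that $w$ is constant.

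Let $Z\to\operatorname{Spec}D_j$ be the quotient by $C$ of the $N$-cover defined by $\nu_j$. It has degree prime to $p$ and is étale outside $pq=0$. Replace $R$ by its normalization in an extension of degree prime to $p$ over which $Z$ splits along $t=1$. This affects neither of our two claims.

By Abhyankar's lemma, $Z$ is now étale along $t=1$ above every height one prime $\mathfrak q$ of $R$. So the Taylor expansions of its functions at the $|N:C|$ points above $t=1$ have coefficients in $\bigcap_{\mathfrak q}R_{\mathfrak q}=R$. Thus $Z$ splits over $R[[t-1]]$. It is therefore étale over $\widehat U$ for some neighbourhood $U$ of $1$.

Every component of $Z$ over $\widehat U$ contains a rational point above $1$, so its closed fibre is geometrically connected. Its stabilizer $M$ is therefore the group used to define $w$, for every $\xi$. By Lemma 4.4, the reduction to $M$ extends over $D_j$. Its inertia classes are constant, and so $w$ is constant.

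**Step 3: the degree is divisible by $p^{s+1}$.** Suppose not. Then some height one prime $\mathfrak p$ of $R$ above $p$ has local degree over $R_0$ not divisible by $p^{s+1}$. Apply Lemma 2.4 at $\mathfrak p$ to the derivations
$$\sum_{u\in I}t_{j,u}\frac{\partial}{\partial t_{j,u}}\qquad(0\le j\le s+1)$$
of $R_0$. Multiply the resulting derivation $\partial$ by an element of $R\setminus\mathfrak p$, so that $\partial R\subseteq R$. Let $j_0$ be an index whose coefficient is a unit at $\mathfrak p$. Extend $\partial$ by $\partial t=0$.

We apply Lemma 4.3 to the $M$-cover over $D_{j_0}\otimes_RR_{\mathfrak p}$. The hypothesis on the decomposition group holds because the $M/C$-cover is étale over $\widehat U$ with geometrically connected closed fibre. We obtain $A(p^e\partial)=A$.

Over $\widehat R_{\mathfrak p}$, the curve is $\mathbb P^1$ with disjoint marked sections. The derivation $\partial$ is tangent to all but at most $r$ of them. By base change, $p^e\partial$ defines a reduction $\nu$ to $N$ at the generic point of $\mathbb P^1_{k(\mathfrak p)}$. By Proposition 2.3(1), it has at most $m$ bad points. By (5), it agrees with every $\nu_j$ over the completed local ring of $D_j$ at $\mathfrak pD_j$.

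Since $R/\mathfrak p$ is henselian, each bad point specializes to just one point of the chain. More than $m$ nodes are not good. So some node $j$ that is not good is not the specialization of any bad point.

Choose an affine neighbourhood $V$ of this node, inside the two adjacent lines, that avoids their other ends and all specializations of bad points. The curve $\Gamma$ of $\nu$ gives a section of $\mathcal Y/N$ over $\widehat V\otimes k(\mathfrak p)$, along which $\mathcal Y/N$ is unramified. This section extends $\nu_{j-1}$ and $\nu_j$. By Lemma 4.4, these reductions extend over $\widehat V$. Thus the node is good, a contradiction. ∎

### 4.4. Proof of Proposition 4.1

Put $X=\Pi\varepsilon_G$ and $Y=\Pi\varepsilon_N$. By Proposition 4.6, $X-Y$ generates a nilpotent ideal in the $k$-algebra generated by $X$ and $Y$.

For an eigenvalue $\zeta$ of $\psi$, let $V_\zeta\subseteq\mathcal O^{\mathcal S}$ be its eigenlattice. It is saturated and stable under $X$ and $Y$. The two operators agree on every composition factor of $V_\zeta\otimes k$. So they have the same number of unit eigenvalues on $V_\zeta$.

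Write $d_\zeta(B)$ for the multiplicity of $\zeta$ on the span of $\mathrm{Irr}(B)$. The operator $X$ has rank at most $d_\zeta(B)$ on $V_\zeta$. The operator $Y$ is block triangular, with diagonal blocks $0$ and $\Pi_{NN}\varepsilon_N$. By Lemma 4.5 it has at least $d_\zeta(B_N)$ unit eigenvalues on $V_\zeta$. Hence
$$d_\zeta(B_N)\le d_\zeta(B)\quad\text{for all }\zeta.$$

By Theorem A and [KR, §5], we have $k(B_N)=k(B)$. So all these inequalities are equalities. Taking the trace of $\psi$ proves the proposition. ∎

## 5. Proof of Theorem B

We prove by induction on $|G|$ that, for every $\psi$ as in §4,
$$|\mathrm{Irr}(B)^\psi|=|\mathrm{Irr}(b)^\psi|,\qquad |\mathrm{IBr}(B)^\psi|=|\mathrm{IBr}(b)^\psi|. \tag{8}$$
Theorem B is the case $\alpha=1$. Brauer correspondence commutes with $\psi$, so we may assume that $B$ is $\psi$-stable. We may also assume $P\ne1$.

By Burnside's theorem, the classes of $p$-elements of $G$ correspond to the $N_G(P)$-orbits on $P$. For a representative $u$ of a $\psi$-stable orbit, compose $\psi$ with conjugation by an element of $N_G(P)$ to obtain $\psi_u$ fixing $u$. The automorphism underlying $\psi_u$ stabilizes $C_G(u)$ and $P$.

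Brauer's second main theorem decomposes the span of $\mathrm{Irr}(B)$ according to $p$-sections. Taking the trace of $\psi$ gives
$$|\mathrm{Irr}(B)^\psi|=\sum_u\ \sum_{c^G=B}|\mathrm{IBr}(c)^{\psi_u}|, \tag{9}$$
where $c$ runs over blocks of $C_G(u)$. The same formula holds for $b$.

Since $P$ is abelian, these blocks $c$ have defect group $P$. Their Brauer correspondents are exactly the blocks of $C_{N_G(P)}(u)$ that induce to $b$. By induction, the terms of (9) for $B$ and for $b$ agree whenever $C_G(u)<G$.

Suppose first that $Q=O_p(G)\ne1$. The subgroup $C_G(Q)$ has index prime to $p$, and its blocks correspond bijectively to those of $C_G(Q)/Q$. So the blocks of $G/Q$ dominated by $B$ have defect group $P/Q$. Their Brauer correspondents are the blocks of $N_G(P)/Q$ dominated by $b$, since Green correspondence commutes with inflation and respects block induction.

As $Q$ acts trivially on simple modules, induction applied to $G/Q$ gives the second equality in (8), for all $\psi$. This also covers the terms of (9) with $u$ central, and so gives the first equality.

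Suppose finally that $O_p(G)=1$. Then $N<G$. Proposition 4.1 and induction applied to $N$ give the first equality in (8). The terms of (9) with $u\ne1$ agree by induction. Hence the terms with $u=1$ agree, which is the second equality. ∎
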